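\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

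\title[Generic ordinarity]{Generic ordinarity for subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that modulo all large primes, a smooth subvariety of a complex abelian variety becomes ordinary after a general twist. This extends Raynaud's theta divisor from curves to any dimension, and it implies that the Newton and Hodge polygons of almost all character twists coincide. In every fixed characteristic there are counterexamples. The proof uses the Tannakian category of perverse sheaves under convolution to pass from character twists to an algebraic family of varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$, with absolute Frobenius $F$. The locally exact differential forms make up vector bundles
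\[
 B^i \;=\; \mathrm{im}\bigl(d: F_*\Omega_X^{i-1}\longrightarrow F_*\Omega_X^i\bigr), \qquad 1\leq i\leq n,
\]
and $X$ is called ordinary if $H^\bullet(X,B^i)=0$ for all $i$, see~\cite{BK}. In the absence of torsion this says that the Newton polygons of $X$, which lie above the Hodge polygons by Mazur's theorem~\cite{Mz}, are equal to them. One expects every smooth projective variety in characteristic zero to have a dense set of ordinary reductions. This is open already for curves, and supersingular elliptic curves show that one cannot hope for all but finitely many.

\medskip

The situation improves if twists are allowed. Raynaud~\cite{Ra} has shown that on every curve one has $H^\bullet(X,B^1\otimes L)=0$ for all line bundles $L$ outside a divisor in the Jacobian, a result which is basic for anabelian geometry in positive characteristic~\cite{Ta}. His argument is special to curves. Let us call a smooth subvariety $X$ of an abelian variety $A$ {\em generically ordinary} if
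\[
 H^\bullet(X,B^i\otimes L)\;=\;0 \quad \textnormal{for all } i
\]
holds for some $L\in \Pic^0(A)$, and hence for all $L$ in a dense open subset. Our main result is

\begin{thm}\label{thm:main}
Let $X$ be a smooth closed subvariety of a complex abelian variety $A$. Then almost all reductions of $X\subseteq A$ are generically ordinary.
\end{thm}

Here subvarieties are irreducible, and we use the following terminology. Choose a smooth model of $X\subseteq A$ over a finitely generated subring $R\subset\bbC$. A {\em reduction} is the geometric fibre at a closed point of $\Spec(R)$, and {\em almost all} refers to all closed points of a dense open subset. By Chevalley's theorem we are free to enlarge $R$. Over a number field the theorem thus excludes only finitely many primes. In particular it applies to primes where $A$ itself is supersingular.

\medskip

The generic vanishing theorem of Kr\"amer and Weissauer~\cite{KW} says that the cohomology of most character twists of $X$ is concentrated in degree $n$; see also \cite{Sch}, \cite{BSS} and, for arbitrary characteristic, \cite{RS}. Theorem~\ref{thm:main} determines the slopes of Frobenius on the one group that remains.

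\begin{thm}\label{thm:newton}
For almost all reductions of $X\subseteq A$ the following holds. Let $g=\dim(A)$ and let $m$ run through the integers prime to the characteristic. Then for all but $O(m^{2g-1})$ of the $m^{2g}$ characters of $\pi_1(A)$ of order dividing $m$, the twisted crystalline cohomology of $X$ is concentrated in degree $n$ and its Newton polygon is equal to its Hodge polygon.
\end{thm}

So the \'etale covers $[m]^{-1}(X)$ are ordinary up to a proportion $O(1/m)$ of their cohomology. Unlike Raynaud's theorem, these results need a condition on the characteristic.

\begin{thm}\label{thm:counter}
Every abelian variety of dimension $g\geq 2$ over an algebraically closed field of characteristic $p>0$ contains smooth ample divisors that are not generically ordinary.
\end{thm}

We stress that $X$ is arbitrary in theorem~\ref{thm:main}, in contrast with results on the generic member of a family such as~\cite{Il}. The generic vanishing theorem for Cartier modules~\cite{HP} is also of a different nature, since it holds up to nilpotence, whereas the issue here is to exclude nilpotence. On the other hand our method says nothing about the trivial twist, so it falls short of the conjecture on ordinary reductions, and we do not make the excluded primes explicit.

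\medskip

We deduce theorem~\ref{thm:newton} in section~\ref{sec:newton} and prove theorem~\ref{thm:counter} in section~\ref{sec:counter}. The proof of theorem~\ref{thm:main} takes up sections~\ref{sec:tannaka} -- \ref{sec:proof}. For an algebraic family of varieties one can produce unit roots from the fact, familiar from work of Igusa, Manin and Katz~\cite{Ka1}, that the image of Frobenius modulo $p$ is horizontal for the Gau\ss--Manin connection. There is no such connection in the direction of the twist. However, the exterior powers of the twisted cohomology are the Fourier coefficients of a convolution power on $A$, and the latter does come from an algebraic family. To exploit this we need two facts. The first is that the Tannaka group of $X$ from~\cite{KW} is split over $\bbQ$, which we get from the microlocal tori of Kr\"amer~\cite{Kr}. It ensures that Frobenius preserves the relevant summand of the family. The second is the minimal slope theorem of Tsuzuki~\cite{Ts} and D'Addezio~\cite{DA}, which prevents cancellation in the Fourier inversion.

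\section{Newton polygons of character twists}\label{sec:newton}

Let $X\subseteq A$ be as in theorem~\ref{thm:main}, with $n=\dim(X)$. For $0\leq a\leq n$ and $1\leq i\leq n$ put
\[
 h^a=(-1)^{n-a}\chi(X,\Omega_X^a), \qquad r_i=\sum_{a<i}h^a, \qquad w_i=\sum_{a<i}a\,h^a .
\]
The Hodge polygon has slope $a$ with multiplicity $h^a$, so its inner vertices are among the points $(r_i,w_i)$.

\begin{lem}\label{lem:thin}
There are non-zero abelian subvarieties $A_1,\dots,A_t\subseteq A$ and an integer $e\geq 1$ such that on almost all reductions we have $H^b(X,\Omega_X^a\otimes L)=0$ for $a+b\neq n$ and all $L\in\Pic^0(A)$ outside
\[
 \Sigma\;=\;\{\,L \mid L^e \textnormal{ is trivial on } A_j \textnormal{ for some } j\,\}.
\]
\end{lem}

{\em Proof.} Over $\bbC$ this follows from \cite[lemma~11.2]{KW} and the Hodge decomposition for unitary local systems. The line bundles that violate the claim form a constructible subset of the dual abelian scheme over $R$, and its generic fibre is empty. \qed

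\medskip

We always take $R$ smooth over $\bbZ$. Consider a reduction as in the lemma over $k=\overline{\bbF}_p$ with $p>n+1$, and lift it to $W=W(k)$ by a homomorphism $R\to W$. Let $L\notin\Sigma$ be of finite order prime to $p$. Then also $L^p\notin\Sigma$. The bundle $L$ lifts to a flat bundle of the same order over $W$, whose de Rham cohomology on $X$ is a free module $M_L$ in degree $n$, with a Hodge filtration whose graded pieces are free of rank $h^a$. The crystalline Frobenius is a semilinear map $\varphi: M_L\to M_{L^p}$. If $L^{p^f}\cong L$, the slopes of $\varphi^f$ divided by $f$ define the Newton polygon of $L$.

\begin{lem}\label{lem:hasse}
Put $r=r_i$ and $w=w_i$. Then $\Phi=p^{-w}\wedge^r\varphi$ maps $\wedge^rM_L$ to $\wedge^rM_{L^p}$ and has rank one modulo $p$. Its square $\wedge^rM_L\to\wedge^rM_{L^{p^2}}$ is non-zero modulo $p$ iff $H^\bullet(X,B^i\otimes L)=0$.
\end{lem}

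{\em Proof.} Choose a splitting $M_L=\bigoplus_a M^a$ of the Hodge filtration. Applying \cite{FM} and \cite{DI} to the cyclic cover defined by $L$, we get
\[
 M_{L^p}\;=\;\bigoplus_a p^{-a}\varphi(M^a),
\]
and the summands with $a<i$ reduce modulo $p$ to the step
\[
 C\;=\;H^n(X,\tau_{<i}(F_*\Omega_X^\bullet\otimes L))
\]
of the conjugate filtration. Hence $\Phi$ is integral. Modulo $p$ it factors over the determinant of $M_L/(\Fil^i+pM_L)$, and its image is $\wedge^rC$. So its square is non-zero modulo $p$ iff $C$ maps isomorphically to
\[
 M_{L^p}/(\Fil^i+pM_{L^p})\;=\;H^n(X,F_*\Omega_X^{<i}\otimes L).
\]
Both complexes have no cohomology in other degrees, and the cokernel of the inclusion $\tau_{<i}(F_*\Omega_X^\bullet)\hookrightarrow F_*\Omega_X^{<i}$ is $B^i[1-i]$. \qed

\medskip

{\em Proof of theorem~\ref{thm:newton}.} By theorem~\ref{thm:main} there is a proper closed subset $\Delta\subset\Pic^0(A)$ which contains $\Sigma$ and all $L$ with $H^\bullet(X,B^i\otimes L)\neq0$ for some $i$. If no $L^{p^j}$ lies in $\Delta$, then by lemma~\ref{lem:hasse} all iterates of $\Phi$ are non-zero modulo $p$. The Newton polygon of $L$ then passes through all points $(r_i,w_i)$, so it is the Hodge polygon. Now the $m$-torsion points are cut out by divisors of degree $O(m^2)$, so by B\'ezout's theorem $O(m^{2g-2})$ of them lie in $\Delta$. Each of their orbits under $L\mapsto L^p$ has at most $m$ elements. \qed

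\section{Counterexamples in a fixed characteristic}\label{sec:counter}

Let $A$ be as in theorem~\ref{thm:counter} and let $T$ be a very ample line bundle on it. For $\nu\geq1$ consider the divisor $X$ defined by
\[
 \theta\;=\;s_0^p\,t_0+\cdots+s_g^p\,t_g\;\in\;H^0(A,T^{p\nu+1})
\]
with general sections $t_j\in H^0(A,T)$ and $s_j\in H^0(A,T^\nu)$.

\medskip

{\em Proof of theorem~\ref{thm:counter}.} The bundle of first order jets of $T$ has rank $g+1$ and is generated by the jets of global sections. So the locus where the jets of the $t_j$ satisfy exactly $c$ independent linear relations has codimension at least $c^2$. A point $x$ of this locus is singular on $X$ iff the $s_j(x)^p$ form such a relation, which imposes $g+1-c$ conditions on the $s_j$. Since $c^2+g+1-c>g$, the divisor $X$ is smooth.

\medskip

Let $L\in\Pic^0(A)$ with $L^p$ non-trivial. The space $H^0(X,B^{g-1}\otimes L)$ is the kernel of the Cartier operator $H^0(X,\omega_X\otimes L^p)\to H^0(X,\omega_X\otimes L)$. Via the Poincar\'e residue this is the map
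\[
 H^0(A,T^{p\nu+1}\otimes L^p)\longrightarrow H^0(A,T^{p\nu+1}\otimes L), \qquad u\mapsto C_A(u\,\theta^{p-1}),
\]
where $C_A$ is the Cartier operator of $A$. Now $\theta^{p-1}$ is a linear combination of the monomials $s^{p\alpha}t^\alpha$ with $|\alpha|=p-1$, and
\[
 C_A(u\,s^{p\alpha}t^\alpha)\;=\;s^\alpha\,C_A(u\,t^\alpha)\;\in\;s^\alpha\cdot H^0(A,T^{\nu+1}\otimes L).
\]
So the image has dimension at most $\binom{p-1+g}{g}(\nu+1)^g\chi(T)$, while the source has dimension $(p\nu+1)^g\chi(T)$. For $g\geq2$ we have $\binom{p-1+g}{g}<p^g$, hence the kernel is non-zero for large $\nu$. \qed

\section{Splitting the Tannaka group}\label{sec:tannaka}

In this section and the next we work over $\bbC$. We first recall what we need from~\cite{KW}. Perverse sheaves on $A$ have non-negative Euler characteristic~\cite{FK}, and those of Euler characteristic zero are called negligible. Modulo these, the perverse sheaves form a Tannakian category under the convolution product $*$, with the skyscraper sheaf $\delta_0$ as unit and with dual $P^\vee=[-1]^*DP$. On each finitely generated subcategory, $P\mapsto H^0(A,P_\chi)$ is a fibre functor for most characters $\chi$. By \cite[prop.~10.1]{KW}, a simple negligible perverse sheaf is invariant under translations by a non-zero abelian subvariety, and a simple perverse sheaf of Euler characteristic one is a skyscraper sheaf $\delta_x$. All perverse sheaves that we convolve will be semisimple of geometric origin, so the decomposition theorem applies to them.

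\medskip

We will use a second fibre functor, a Betti version of the one in~\cite{Kr}. Fix a holomorphic $1$-form $\xi$ on $A$ whose restriction to every non-zero abelian subvariety is non-zero. For $x\in A$ let $f_x$ be the local primitive of $\xi$ with $f_x(x)=0$, and put
\[
 \omega_x(P)\;=\;\bigl(R\Gamma_{\{\mathrm{Re}\, f_x\,\geq\, 0\}}P\bigr)_x , \qquad \omega(P)\;=\;\bigoplus_{x\in A}\omega_x(P).
\]
The points with $\omega_x(P)\neq0$ will be called the {\em weights} of $P$.

\begin{lem}\label{lem:fibre}
The functor $\omega$ is a fibre functor on perverse sheaves modulo negligible ones, with coefficients in $\bbQ$ or in $\bbC$. Its grading by the group $A$ is compatible with tensor products.
\end{lem}

{\em Proof.} The singular support of $P$ is a conic Lagrangian subvariety of $T^*A$. So $\xi$ vanishes on the subvariety of all $x\in A$ for which $(x,\xi)$ lies in it, and by our choice of $\xi$ this subvariety is finite. Since $\omega_x(P)$ is the stalk of the perverse sheaf of vanishing cycles for $f_x$, it is then concentrated in degree zero, and $\dim\omega(P)=\chi(P)$ by the index theorem \cite[sect.~8.6, 9.5, 10.3]{KS}. By proper base change and the Thom--Sebastiani theorem~\cite{Ms}, the exterior product on local cohomology gives isomorphisms
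\[
 \bigoplus_{y+z=x}\omega_y(P)\otimes\omega_z(P')\;\stackrel{\sim}{\longrightarrow}\;\omega_x(P*P').
\]
Being exterior products, they respect the associativity and commutativity constraints. \qed

\medskip

In particular a non-negligible perverse sheaf is invariant under only finitely many translations, since these preserve its finite set of weights.

\medskip

From now on assume that $X\subseteq A$ has trivial stabilizer, and let $\delta_X=\bbQ_X[n]$. We take $\xi$ very general. Then $\xi|_X$ has only non-degenerate zeros. No two of them differ by a torsion point, because the conormal variety of $X$ meets each of its non-trivial translates in dimension less than $g$. So $V=\omega(\delta_X)$ is a sum of lines whose weights are distinct modulo torsion. Let $G\subseteq\mathrm{GL}(V)$ be the Tannaka group of $\delta_X$, a reductive group over $\bbQ$.

\begin{prop}\label{prop:split}
With these assumptions the following holds.
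\begin{itemize}
\item[(a)] The group $G^0$ is split over $\bbQ$ and acts absolutely irreducibly on $V$, and we have $G\subseteq G^0\cdot\bbG_m$.
\item[(b)] Over $\bbC$, every simple object $P\not\cong\delta_0$ of the Tannakian category generated by $\delta_X$ has a non-zero weight.
\end{itemize}
\end{prop}

{\em Proof.} (a) By a theorem of Weissauer~\cite{We}, see also~\cite{Po}, the complex representations of $G/G^0$ correspond to sums of skyscraper sheaves $\delta_x$ in torsion points $x$. So $\End_{G^0}(V_\bbC)$ is a sum of spaces $\Hom(\delta_x*\delta_X,\delta_X)$. It has dimension one since the stabilizer of $X$ is trivial.

\medskip

Let $H$ be the Cartier dual of the subgroup of $A$ generated by the weights of $\delta_X$. The grading embeds $H$ in $G$. As $H$ acts on $\delta_x$ by the character $x$, it surjects onto $G/G^0$. The torus $H^0$ acts on $V$ with distinct characters. So its centralizer $T$ in $G^0$ is diagonal over $\bbQ$ and hence is a split maximal torus. Elements of $H$ centralize $T$, so they act on $G^0$ by inner automorphisms. By Schur's lemma they lie in $G^0\cdot\bbG_m$.

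\medskip

(b) Suppose that $H$ acts trivially on $\omega(P)$. No root of $G^0$ is trivial on $H^0$, so all root subgroups act trivially as well. By (a) then $G$ acts through a commutative quotient. Hence $P$ has dimension one, so $P=\delta_x$ for some $x$, and $x=0$. \qed

\medskip

Now fix $i$ and put $r=r_i$ and $w=w_i$. We assume $r>0$. The symmetric group $\mathfrak S_r$ acts on $\delta_X^{*r}$ by permuting the factors of $X^r$. Let $K$ be the summand on which it acts by $\sgn^{n+1}$. By the Koszul sign rule this is the $r$-th exterior power of $\delta_X$. It is the direct sum of a perverse sheaf $K_0$ without negligible constituents and of shifts of negligible perverse sheaves.

\begin{cor}\label{cor:Q}
The algebra $\End(K_0)$ is a product of matrix algebras over $\bbQ$. Furthermore $K_0$ has an absolutely simple summand $Q$ of multiplicity one such that the Hodge filtration on $H^0(A,Q_\chi)$ has a non-zero graded piece in degree $w$, for a general torsion character $\chi$.
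\end{cor}

{\em Proof.} The first claim follows from proposition~\ref{prop:split}(a). For the second, realize $G_\bbC$ on $V_\chi=H^n(X,\bbC_\chi)$ and let $\mu:\bbG_m\to\mathrm{GL}(V_\chi)$ be the Hodge grading. The invariants of $G$ in a tensor product of copies of $V_\chi$ and of its dual are the cohomology of the $\delta_0$-isotypic part of a convolution product. This part underlies a Hodge submodule~\cite{Sa1}, so $\mu$ preserves the invariants. As a reductive group is determined by its invariants, $\mu$ normalizes $G$. It acts on $G^0$ by inner automorphisms since $\bbG_m$ is connected, so it factors over $G^0\cdot\bbG_m$.

\medskip

It follows that $\End_G(\wedge^rV_\chi)$ commutes with $\mu$. The part of $\wedge^rV_\chi$ of lowest Hodge degree is a line, of degree $w$. This line is then stable under $\End_G(\wedge^rV_\chi)$, so it lies in an isotypic component of multiplicity one. \qed

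\section{An auxiliary family}\label{sec:family}

The support of $Q$ may be small. To obtain a smooth family over an open subset of $A$ we convolve once more. For each of the finitely many simple non-negligible summands $P\not\cong\delta_0$ of $K_0*K_0^\vee$ over $\bbC$, choose a weight $x_P\neq0$ by proposition~\ref{prop:split}(b). Let $M$ be a sufficiently ample line bundle on $A$ and $D\in|M^2|$ a general divisor. Then $D$ is smooth, and there is no point $x$ such that $\xi|_D$ has zeros in both $x$ and $x+x_P$. Indeed, for given $x$ this would impose $2g$ conditions on $D$.

\medskip

Let $\pi:A'\to A$ be the double cover defined by $D$ and $M$, and let $\calL$ be the anti-invariant part of $\pi_*\bbQ[g]$. Its weights are zeros of $\xi|_D$.

\begin{lem}\label{lem:double}
The functor $P\mapsto P*\calL$ is $t$-exact. It is fully faithful on summands of $K_0$, and it sends the simple ones to absolutely simple non-negligible perverse sheaves with support $A$.
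\end{lem}

{\em Proof.} The perverse sheaf $\calL$ is both the $!$-extension and the $*$-extension of its restriction to $A\setminus D$, and the sum morphism $A\times(A\setminus D)\to A$ is affine. So the $t$-exactness follows from Artin's vanishing theorem, and the same holds for $\calL^\vee$.

\medskip

Let $Q_1,Q_2$ be simple summands of $K_0$. For any negligible perverse sheaf $N$ we have $\Hom(N,Q_1*\calL)=\Hom(N*\calL^\vee,Q_1)=0$. So $Q_1*\calL$ has no negligible summands, and we may compute in the Tannakian category. There
\[
 \Hom(Q_1*\calL,Q_2*\calL)\;=\;\Hom(Q_1*Q_2^\vee,\calL*\calL^\vee).
\]
Since no $x_P$ is a weight of $\calL*\calL^\vee$, only $\delta_0$ contributes to the right hand side, which therefore equals $\Hom(Q_1,Q_2)$.

\medskip

Finally, for a general point $x\in A$ the complex $Q_1|_{x-D}[-1]$ is perverse, so the generic rank of $Q_1*\calL$ is $\chi(Q_1)+\chi(Q_1|_{x-D}[-1])\geq\chi(Q_1)>0$. \qed

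\medskip

Consider the morphism
\[
 f:\;\;Z\;=\;X^r\times A'\longrightarrow A, \qquad (x_1,\dots,x_r,y)\mapsto x_1+\cdots+x_r+\pi(y).
\]
It is invariant under $\mathfrak S_r\times\bbZ/2\bbZ$. Let $\epsilon$ be the character of this group which is $\sgn^{n+1}$ on the first factor and non-trivial on the second. Over some affine dense open subset $U\subset A$ the morphism $f$ is smooth, with fibres $Z_x$ of dimension $d=rn$. On $U$ we put
\[
 \calH^\nu=(R^\nu f_*\bbQ)^\epsilon \quad\textnormal{and}\quad \calH=\calH^d .
\]
Then $\calH[g]$ is the restriction of the perverse cohomology sheaf ${}^pH^0(K*\calL)$. By lemma~\ref{lem:double} it is the sum of the restriction of $K_0*\calL$ and of a part $\calN[g]$ that comes from negligible perverse sheaves. Write
\[
 \calH\;=\;\calW\oplus\calW' \quad\textnormal{with}\quad \calW[g]\;=\;(Q*\calL)|_U .
\]
The local system $\calW$ is absolutely irreducible and does not occur in $\calW'$, so this is a decomposition of variations of Hodge structures. Let $a_0$ be the smallest degree in which the Hodge filtration of $\calW$ has a non-zero graded piece.

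\begin{lem}\label{lem:W}
We have $a_0\leq w$. Furthermore, the union $\Theta\subset A$ of all prime divisors around which $\calW$ has non-trivial local monodromy is ample.
\end{lem}

{\em Proof.} The Hodge types $(a,b)$ of $\calW$ satisfy $a,b\leq d-a_0$. For a pure Hodge module with strict support, the index of the first non-zero step of the Hodge filtration can be read off on any dense open subset~\cite{Sa2}. Applying this on an \'etale cover of $A$, we see that for torsion characters $\chi$ the Hodge types of $H^0(A,(Q*\calL)_\chi)$ satisfy $a,b\leq d-a_0+g$. Since here $a+b=d+g$, we get $a\geq a_0$. On the other hand
\[
 H^0(A,(Q*\calL)_\chi)\;=\;H^0(A,Q_\chi)\otimes H^0(A,\calL_\chi)
\]
for general $\chi$. The first factor has a piece of degree $w$ by corollary~\ref{cor:Q}. The second has a piece of degree zero, the top cohomology of a twist of $M^{-1}$. Hence $w\geq a_0$.

\medskip

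The local system $\calW$ extends to $A\setminus\Theta$. If $\Theta$ were not ample, some non-zero abelian subvariety would act on $A\setminus\Theta$ by translations. These are homotopic to the identity, so they would fix $\calW$ and hence $Q*\calL$ up to isomorphism. This is impossible as $Q*\calL$ is not negligible. \qed

\medskip

We do not know that the summand $\calW$ is cut out by an algebraic cycle. The next lemma will serve as a substitute. For $c\in A$ let $t_c$ denote the translation by $c$. Since the negligible simple summands of ${}^pH^0(K*\calL)$ have infinite stabilizers and the others have finite ones, there is a finite set $S\subset A$ with the following properties: Each negligible simple summand is invariant under some $t_c$ with $c\in S$, and no summand of $K_0*\calL$ is a translate of a summand of ${}^pH^0(K*\calL)$ by such a point $c$. Fix $u\in U$ with $u+S\subset U$. For $c\in S\cup\{0\}$ let
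\[
 E_c\;\subseteq\;\Hom(\calH_{u+c},\calH_u)
\]
be the space of stalks of morphisms $t_c^*\calH\to\calH$ over $U\cap(U-c)$.

\begin{lem}\label{lem:motivic}
With notations as above, the following holds.
\begin{itemize}
\item[(a)] Each $E_c$ is the image of $H^{2d}(Y_c,\bbQ)(d)$ for some smooth projective variety $Y_c\supseteq Z_{u+c}\times Z_u$, under the map given by restriction, the K\"unneth formula, Poincar\'e duality and the projector for $\epsilon$.
\item[(b)] The stalk $\calN_u$ is the sum of the images of all elements of $E_c$ for $c\in S$.
\item[(c)] The image $\bar E$ of $E_0$ in $\End(\calH_u/\calN_u)$ is a product of matrix algebras over $\bbQ$, and $\calW'_u/\calN_u$ is the kernel of one of its central idempotents.
\end{itemize}
\end{lem}

{\em Proof.} For (a) take a smooth compactification of the fibre product of the two families over $U\cap(U-c)$ and apply the theorem of the fixed part \cite[th.~4.1.1]{De}. Part (b) holds by our choice of $S$. For (c) note that $\bar E=\End(K_0)$ by lemma~\ref{lem:double}, and use corollary~\ref{cor:Q}. \qed

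\section{Reduction modulo large primes}\label{sec:reduction}

We keep the notation for the above local systems when we pass to the associated algebraic vector bundles with their Gau\ss--Manin connection $\nabla$. Enlarging $R$, we may assume the following.

\medskip

\begin{itemize}
\item[(R1)] All data from section~\ref{sec:family} are defined over $R$, which is smooth over $\bbZ$. The $Y_c$ are smooth and projective over $R$, and $f$ is smooth over $U$ with locally free Hodge cohomology. The decomposition $\calH=\calW\oplus\calW'$ is compatible with the Hodge filtration.
\smallskip
\item[(R2)] The scheme $U$ has a smooth compactification by a relative normal crossing divisor, to which $\calW$ extends with logarithmic poles. The components of $A\setminus U$ are flat over $R$, their fibres are geometrically integral and pairwise distinct, and $\Theta$ is relatively ample.
\smallskip
\item[(R3)] The annihilator of $\Fil^{a_0+1}\calW$ and its iterated derivatives under $\nabla$ generate the dual bundle of $\calW$.
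\smallskip
\item[(R4)] All residue characteristics $p$ are bigger than $r+d+2$ and $\mathrm{rank}(\calH)+1$, and they are prime to the denominators of the exponents of $\calW$.
\end{itemize}

\medskip

Note that (R3) holds over $\bbC$ since $\calW$ is irreducible, and that it involves only finitely many derivatives.

\medskip

Fix a closed point of $\Spec(R)$ with residue field $\bbF_q$. Sending \'etale coordinates to algebraically independent elements, we lift it to an {\em injective} homomorphism $R\to W(\bbF_q)$. We embed $\Qpbar$ in $\bbC$ compatibly with $R\subset\bbC$. The connections $\calH^\nu$ define overconvergent $F$-isocrystals on the special fibre $U_0$ of $U$, whose fibres are the $\epsilon$-parts of the crystalline cohomology of the fibres of $f$, see \cite{Be} and \cite{La}. They are pure of weight $\nu$ by~\cite{KM}.

\medskip

For an overconvergent isocrystal on a dense open subset of an abelian variety, we define its {\em singular divisor} to be the union of all prime divisors over $\overline{\bbF}_p$ across whose generic points it does not extend.

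\begin{prop}\label{prop:crystal}
The Frobenius of $\calH$ preserves $\calW'$. The resulting overconvergent $F$-isocrystal $\calW=\calH/\calW'$ has the following properties.
\begin{itemize}
\item[(a)] Its smallest generic slope is $a_0$.
\item[(b)] It is geometrically irreducible, and its singular divisor is ample.
\end{itemize}
\end{prop}

{\em Proof.} Parts (a) and (b) of lemma~\ref{lem:motivic} define the spaces $E_c$, $\calN_u$ and the algebra $\bar E$ in Betti, de Rham, $p$-adic \'etale and crystalline cohomology, compatibly with all comparison isomorphisms. So the crystalline comparison theorem~\cite{Fa} gives an isomorphism of algebras
\[
 \bar E_{et}\otimes B_{cris}\;\cong\;\bar E_{cris}\otimes B_{cris}
\]
that commutes with the Frobenius $\varphi$, where $\varphi$ acts trivially on $\bar E_{et}$. By part (c) of the lemma the center of $\bar E_{et}$ is a product of copies of $\bbQ_p$. Since $B_{cris}$ is a domain, all central idempotents on the left hand side lie in $\bar E_{et}$. Hence $\varphi$ fixes all central idempotents of $\bar E_{cris}$, so it preserves the fibre of $\calW'$ at the reduction of $u$. Thus $\calW'$ and the image of its Frobenius pull-back are two subisocrystals of $\calH$ with the same fibre in one point, and they coincide.

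\medskip

(a) Choose a Frobenius lift on the $p$-adic completion of an affine open subset of $U$. By \cite[th.~6.2]{Fa} we have $\varphi(\Fil^a\calH)\subseteq p^a\calH$, and the $p^{-a}\varphi(\Fil^a\calH)$ together generate $\calH$. Both properties pass to the quotient $\calW$. For a local splitting $\calW=\bigoplus_{a\geq a_0}\calW^a$ of the Hodge filtration, the linearization of $\bigoplus_a p^{-a}\varphi$ is therefore surjective and hence an isomorphism. Let $\overline{\calW}$ be the fibre of $\calW$ at the generic point of $U_0$. It follows that $p^{-a_0}\varphi$ induces a $p$-linear map
\[
 \psi:\;\overline{\calW}\longrightarrow\overline{\calW} \quad\textnormal{with kernel}\quad \Fil^{a_0+1}\overline{\calW}.
\]
Its values are horizontal, because $\varphi$ is horizontal and the differential of the Frobenius lift is divisible by $p$.

\medskip

Put $N_0=\overline{\calW}$ and let $N_{j+1}$ be the span of $\psi(N_j)$ over the function field of $U_0$. Each $N_j$ is stable under $\nabla$. By (R3) no non-zero subspace with this property is contained in $\Fil^{a_0+1}\overline{\calW}$, so $N_j\neq0$ implies $N_{j+1}\neq0$. Hence $\psi$ is not nilpotent, which proves (a).

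\medskip

(b) By (R2) and the comparison theorem of~\cite{BC} for regular connections with rational exponents, the horizontal overconvergent endomorphisms of $\calW$ are algebraic. So they are scalars. Since pure overconvergent $F$-isocrystals are geometrically semisimple \cite[th.~4.3.1]{AC}, the irreducibility follows.

\medskip

It remains to see that the singular divisor contains the reduction of $\Theta$. Suppose that $\calW$ extends across a general point of one of its components. After an unramified extension of $W(\bbF_q)$, choose a smooth curve through a lift of this point which is transversal to $\Theta$. On the corresponding residue disk the connection $\calW$ has a single singularity, at the center. It is regular, and its residue $C$ can be normalized to have rational eigenvalues in $[0,1)$. Then $C\neq0$ by the definition of $\Theta$. By Christol's transfer theorem \cite[th.~13.7.1]{Ke2}, a regular connection on the disk with such exponents which is overconvergent is isomorphic to $d+C\,dz/z$. This has no basis of horizontal sections on any annulus around the center, whereas an isocrystal that extends to the point has one near the boundary of the disk. \qed

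\section{Proof of the ordinarity theorem}\label{sec:proof}

We can now prove theorem~\ref{thm:main}. It suffices to treat one index $i$ at a time. If $r_i=0$, then for $L,L^p\notin\Sigma$ both complexes in the proof of lemma~\ref{lem:hasse} are acyclic and we are done. This covers the case where the stabilizer of $X$ is infinite, since then all $h^a$ vanish. If the stabilizer is a finite group $\Gamma$, then for $p\nmid|\Gamma|$ we have
\[
 H^\bullet(X,B^i\otimes L)\;=\;\bigoplus_{L'}\;H^\bullet(X/\Gamma,B^i\otimes L'),
\]
where $L'\in\Pic^0(A/\Gamma)$ runs through the preimages of $L$. So we may assume that the stabilizer is trivial and that $r=r_i>0$, and the previous sections apply. Take a closed point of $\Spec(R)$ for which lemma~\ref{lem:thin} and (R1) -- (R4) hold. From now on $X$, $A$ and $Z$ denote the fibres over $\bbF_q$. We argue by contradiction and suppose that
\begin{equation}\label{eq:fail}
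 H^\bullet(X,B^i\otimes L)\;\neq\;0 \quad\textnormal{for all } L\in\Pic^0(A)(\overline{\bbF}_p).
\end{equation}

\medskip

We begin with some choices. The singular divisor of $\calW$ is ample and so has a finite stabilizer. Hence there are only finitely many $c\in A(\overline{\bbF}_p)$ such that $\calW$ is geometrically isomorphic, on a dense open subset, to a constituent of $t_c^*\calH$. Choose distinct primes $\ell_1,\dots,\ell_t$ that divide neither $pe$ nor the order of any of these points $c$, and choose points $b_j\in A_j(\overline{\bbF}_p)$ of order $\ell_j$. For $J\subseteq\{1,\dots,t\}$ put $b_J=\sum_{j\in J}b_j$. We enlarge $\bbF_q$ so that the $b_j$ and all points of order $p$ on $A$ are rational. The Frobenius then acts on the points of order dividing $p^\nu$ with $p$-power order, for every $\nu$. So for all $m$ prime to $p$ the groups $A(\bbF_{q^m})$ have the same Sylow $p$-subgroup, which we denote by $\Pi$. Let $v$ be the valuation on $\Qpbar$ with $v(q)=1$.

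\medskip

Fix $m$ prime to $p$, and let $\Fr$ be the Frobenius over $\bbF_{q^m}$. For $x\in A(\bbF_{q^m})$ put
\[
 \theta(x)\;=\;\frac{1}{2\cdot r!}\sum_{\gamma\in\mathfrak S_r\times\bbZ/2\bbZ}\epsilon(\gamma)\cdot\#\{z\in Z_x(\overline{\bbF}_p)\mid\Fr(z)=\gamma z\}
\]
and
\[
 \vartheta(x)\;=\;\sum_{y\in\Pi}\;\sum_{J}\;(-1)^{|J|}\,\theta(x+y+b_J).
\]

\begin{lem}\label{lem:divisible}
Under the assumption~\eqref{eq:fail} we have $v(\vartheta(x))\geq m(w+\tfrac12)$ for all $x\in A(\bbF_{q^m})$.
\end{lem}

{\em Proof.} For a character $\chi:A(\bbF_{q^m})\to\Qpbar^*$ put $\hat\theta(\chi)=\sum_x\chi(x)\theta(x)$. By Fourier inversion
\[
 \vartheta(x)\;=\;\frac{|\Pi|}{|A(\bbF_{q^m})|}\;\sum_\chi\;\chi(x)^{-1}\,\hat\theta(\chi)\,\prod_{j=1}^t\bigl(1-\chi(b_j)^{-1}\bigr),
\]
where $\chi$ runs through the characters of order prime to $p$. The factor in front is a $p$-adic unit. Via the Lang isogeny each such $\chi$ defines a line bundle $L$ of the same order. If $L\in\Sigma$, then $\chi^e$ is trivial on some $A_j(\bbF_{q^m})$. In that case $\chi(b_j)=1$ and the summand vanishes.

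\medskip

So let $L\notin\Sigma$. The crystalline trace formula for the Lang cover~\cite{Ka2} gives numbers $\alpha_1,\dots,\alpha_N$, whose valuations are $m$ times the slopes of the Newton polygon of $L$, such that for all $j\geq1$
\[
 \sum_{x\in X(\bbF_{q^{mj}})}\chi\bigl(x+\Fr(x)+\cdots+\Fr^{j-1}(x)\bigr)\;=\;(-1)^n(\alpha_1^j+\cdots+\alpha_N^j).
\]
Decomposing the permutations in $\mathfrak S_r$ into cycles and applying Newton's formulas, we obtain
\[
 \hat\theta(\chi)\;=\;(-1)^{nr}\,\sigma_r(\alpha_1,\dots,\alpha_N)\cdot\sum_{y\in A(\bbF_{q^m})}\eta(y)\chi(y).
\]
Here $\sigma_r$ is the $r$-th elementary symmetric function, and $\eta(y)\in\{0,\pm1\}$ is the quadratic character of the double cover. The last sum is an algebraic integer. By~\eqref{eq:fail} and lemma~\ref{lem:hasse}, the square of $\Phi=p^{-w}\wedge^r\varphi$ is divisible by $p$ for each of the line bundles $L^{p^j}$. So any $r$ slopes of $L$ add up to at least $w+\frac12$, and the claim follows. \qed

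\medskip

Let $U_1$ be the intersection of the translates $U_0-y-b_J$. In the Grothendieck group of overconvergent $F$-isocrystals on $U_1$ with coefficients in $\Qpbar$, tensored with $\Qpbar$, consider the element
\[
 \calE\;=\;\sum_{\zeta^p=1}\;\sum_{y\in\Pi}\;\sum_{J,\nu}\;\zeta^{-1}(-1)^{|J|+\nu}\;\bigl[\,t_{y+b_J}^*\calH^\nu\otimes\zeta^{\deg}\,\bigr],
\]
where $\zeta^{\deg}$ is the constant object of rank one on which the Frobenius over $\bbF_q$ acts by $\zeta$. By the Lefschetz formula, the trace of $\calE$ at a closed point $x$ of degree $m$ is $p\,\vartheta(x)$ for $m\equiv1$ modulo $p$, and zero otherwise. By lemma~\ref{lem:divisible} and proposition~\ref{prop:slopes} in the appendix, every irreducible object with a non-zero coefficient in $\calE$ then has all its generic slopes $\geq w+\frac12$. But $\calW$ is irreducible and has the generic slope $a_0\leq w$, by proposition~\ref{prop:crystal} and lemma~\ref{lem:W}. So we get a contradiction once we show that its coefficient in $\calE$ is non-zero.

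\medskip

Suppose that $\calW\cong t_{y+b_J}^*\calE'\otimes\zeta^{\deg}$ for an irreducible constituent $\calE'$ of $\calH^\nu$. Then $\nu=d$ by purity. Next $J=\varnothing$, since otherwise the order of $y+b_J$ is divisible by some $\ell_j$. Finally, $\calH$ and $\calW$ have coefficients in the unramified field $W(\bbF_q)[1/p]$. The characteristic polynomials of Frobenius on $\calE'$ therefore have coefficients in an extension of this field of degree at most $\mathrm{rank}(\calH)<p-1$. Comparing determinants at a closed point of degree prime to $p$, we see that $\zeta$ lies in this extension. Hence $\zeta=1$.

\medskip

So every occurrence of $\calW$ in the sum defining $\calE$ has the coefficient $(-1)^d$, and there is at least one such occurrence, for $y=0$. This finishes the proof of theorem~\ref{thm:main}. \qed

\section{Appendix: Minimal slopes}

Let $U$ be a smooth geometrically connected variety of positive dimension over $\bbF_q$, and normalize the valuation on $\Qpbar$ by $v(q)=1$. All $F$-isocrystals in this appendix have coefficients in $\Qpbar$; see~\cite{Ke3} for a survey. The restriction of overconvergent $F$-isocrystals to a dense open subset is fully faithful and preserves irreducibility \cite[sect.~5]{Ke1}. On a suitable such subset the Newton polygon of a given object $\calE$ is constant, and the part of smallest slope is then a convergent subobject $S(\calE)\subseteq\calE$. We use the following theorem from \cite{DA}, see also~\cite{Ts}:

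\medskip

{\em If $\calE$ is an irreducible overconvergent $F$-isocrystal with constant Newton polygon, then the convergent $F$-isocrystal $S(\calE)$ is irreducible, and it determines $\calE$ up to isomorphism among all such objects.}

\begin{prop}\label{prop:slopes}
Let $\calE_1,\dots,\calE_s$ be pairwise non-isomorphic irreducible overconvergent $F$-isocrystals on $U$, and let $c_1,\dots,c_s\in\Qpbar^*$ and $\kappa\in\bbQ$. If
\[
 v\Bigl(\,\sum_jc_j\,\tr(\Fr_x\mid\calE_j)\Bigr)\;\geq\;\kappa\cdot\deg(x)
\]
for all closed points $x\in U$, then all generic slopes of all the $\calE_j$ are $\geq\kappa$.
\end{prop}

{\em Proof.} We may assume that all Newton polygons are constant. Let $\lambda$ be the smallest slope that occurs, say in $\calE_1,\dots,\calE_k$ and in none of the others, and suppose that $\lambda<\kappa$. After a constant twist by $q^{-\lambda}$, the $S(\calE_j)$ with $j\leq k$ are unit root $F$-isocrystals. By~\cite{Cr} they correspond to continuous representations $\rho_j$ of $\pi_1(U)$, which are irreducible and pairwise non-isomorphic by the above theorem. Since $\kappa$ and all other slopes are bigger than $\lambda$, the continuous class function $\sum_{j\leq k}c_j\,\tr(\rho_j)$ tends to zero on the Frobenius elements $\Fr_x$ for $\deg(x)\to\infty$. By Chebotarev's theorem it vanishes identically. This contradicts the linear independence of characters. \qed

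\end{document}
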